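\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{mainA}{Theorem~\ref{thrm:main}}
\newtheorem*{mainB}{Theorem~\ref{thrm:amenable}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tree}{\mathcal{T}}
\DeclareMathOperator{\Aut}{Aut}
\numberwithin{equation}{section}

\begin{document}

\title{Thompson's groups are not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thompson's groups $F$, $T$, and $V$ are not automatic, or even asynchronously automatic, and that the same holds for every finitely generated R\"over--Nekrashevych group. We also prove that every amenable automatic group, and so every solvable automatic group, is virtually abelian. Both proofs combine pumping in a finite state automaton with recurrence for piecewise syndetic sets.
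\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

The word problem in a finitely presented simple group is always solvable, and much recent work asks how complicated its geometry can be. Zaremsky used R\"over--Nekrashevych groups to build finitely presented simple groups with at least exponential Dehn function \cite{zaremsky23}, and the announced proof of the Boone--Higman conjecture \cite{openaiBH} implies that no recursive function bounds the Dehn functions of all finitely presented simple groups. The classical examples lie at the opposite extreme. The Dehn function is quadratic for the Burger--Mozes groups \cite{burger00} and for Thompson's group $T$ \cite{migliorini25}, as it is for the non-simple group $F$ \cite{guba06}. For $V$ it is at most $n^6$ \cite{lorrain26}, and is conjectured to be quadratic.

A standard explanation for a quadratic Dehn function is an \emph{automatic structure} \cite{epstein92}: a regular language of normal forms in which neighboring elements have normal forms that stay uniformly close. The Burger--Mozes groups have one \cite{niblo98}. Whether $F$ has one is a well known question, going back at least to Guba and Sapir \cite{gubasapir97}. The usual obstructions do not apply, since Thompson's groups are of type $\mathrm{F}_\infty$ \cite{brown87} and have polynomial filling functions in all dimensions \cite{weis26}. On the positive side, $F$ has a regular language of normal forms \cite{gubasapir97} and is $1$-counter graph automatic \cite{elder16}, and $T$ is asynchronously combable \cite{funar11}. The negative results known to us concern normal forms that are geodesic, or close to geodesic, in the standard generators of $F$ \cite{cleary06,hauze18}.

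\medskip

We answer the question for $F$, $T$, $V$, and many of their relatives. A group of homeomorphisms of the line or circle is \emph{locally moving} if every non-empty open interval contains the support of a non-trivial element.

\begin{mainA}
Thompson's groups $F$, $T$, and $V$ are not automatic, or even asynchronously automatic. The same holds for every finitely generated group that is a locally moving group of homeomorphisms of the line or circle, a R\"over--Nekrashevych group, or the commutator subgroup of a R\"over--Nekrashevych group.
\end{mainA}

In particular, $T$ is a simple group of type $\mathrm{F}_\infty$ with quadratic Dehn function that is not automatic. The theorem also covers the simple groups $[V_{n+2}(BS(1,n)),V_{n+2}(BS(1,n))]$ of \cite{zaremsky23}. These fail to be asynchronously automatic even though the input group $BS(1,n)$ is asynchronously automatic \cite[Chapter~7]{epstein92}.

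The method settles a second old problem, which asks whether solvable automatic groups are virtually abelian (see the survey \cite{rees22}). This was known for nilpotent groups \cite[Chapter~8]{epstein92}, for polycyclic groups \cite{harkins01}, and for solvable groups that are biautomatic \cite{romankov18}. It turns out that amenability is enough, just as it is for CAT(0) groups \cite{adams98}.

\begin{mainB}
Every amenable automatic group is virtually abelian.
\end{mainB}

A proof that $F$ is non-amenable was announced in \cite{openaiF}. Our arguments do not depend on whether $F$ is amenable.

Here is the idea behind both theorems. The finitely many states of an automaton for the normal forms give a finite cover of the group, and one member $A$ of this cover must be large in the sense of Ramsey theory. Suppose $v$ labels a loop at the corresponding state. If two elements of $A$ differ by $v^nkv^{-n}$, then appending $v^n$ to both gives normal forms whose endpoints differ only by $k$, although the paths were far apart $n$ loops earlier. For large $n$ this is forbidden. On the other hand, a large set cannot avoid all the differences coming from certain configurations in amenable subgroups. In Thompson's groups, such configurations are supplied by elements with disjoint supports.

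Our results do not decide whether $V$ has quadratic Dehn function; they show that an automatic structure cannot be the reason. They also leave open whether $F$ embeds in an automatic group. Finally, they do not cover the Brin--Thompson groups $nV$ \cite{brin04} for $n\ge2$, since our way of finding disjoint supports is one-dimensional.

\medskip

Section~\ref{sec:background} collects what we need about automatic structures and large sets. Section~\ref{sec:pumping} develops the obstruction and proves Theorem~\ref{thrm:amenable}. Section~\ref{sec:examples} applies the obstruction to Thompson's groups and their relatives.

%-------------------------------------------------
\section{Automatic structures and large sets}\label{sec:background}

Throughout, $G$ is a group with a finite symmetric generating set, word norm $|g|$, and word metric $d(g,h)=|g^{-1}h|$. We use the same symbol for a word and the element it represents, and write $\ell(w)$ for the number of letters of a word $w$. The element represented by the first $t$ letters of $w$ is $w(t)$, with $w(t)=w$ for $t\ge\ell(w)$. The image in $G$ of a set of words $P$ is $\overline{P}$.

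\subsection{Automatic structures}

An \emph{automaton} is a finite directed graph with edges labeled by generators. Its vertices are called \emph{states}; one is the \emph{start state} and some are \emph{accept states}. A language is \emph{regular} if it is the set of labels of paths from the start state to an accept state in some automaton. We always assume that every state lies on such a path.

For a state $q$, let $P_q$ be the set of labels of paths from the start state to $q$, and let $A_q=\overline{P_q}$. A \emph{loop at $q$} is the label of a path from $q$ to itself. The \emph{component} of $q$ is the set of states lying on such paths. We say $q'$ \emph{precedes} $q$ if there is a path from $q'$ to $q$ but none from $q$ to $q'$. This is a strict partial order.

Two words $w,w'$ \emph{asynchronously $K$-fellow travel} if there is a sequence of pairs $(i,j)$ running from $(0,0)$ to $(\ell(w),\ell(w'))$, in which each coordinate increases by $0$ or $1$ at each step, such that $d(w(i),w'(j))\le K$ for every pair in the sequence.

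\begin{definition}[Regular combing]
A \emph{regular combing} of $G$ is a regular language $L$ with $\overline L=G$, for which there is $K$ such that any $w,w'\in L$ with $d(w,w')\le1$ asynchronously $K$-fellow travel.
\end{definition}

Fellow traveling constants add along a chain of words. Hence in a regular combing, any $w,w'\in L$ with $d(w,w')\le D$, where $D\ge1$, asynchronously $KD$-fellow travel.

The group $G$ is \emph{automatic} if it has such a language satisfying the synchronous condition that $d(w(t),w'(t))\le K$ for all $t$ whenever $d(w,w')\le 1$. We refer to \cite[Chapter~7]{epstein92} for the larger class of asynchronously automatic groups. Only the following two facts will be used.

\begin{cit}\cite[Section~7.2]{epstein92}\label{cit:async}
Every asynchronously automatic group, and in particular every automatic group, has a regular combing.
\end{cit}

\begin{cit}\cite[Theorems~2.3.5 and~2.5.1, Lemma~2.3.9]{epstein92}\label{cit:sync}
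If $G$ is automatic, then there are a regular language $L$ mapping bijectively onto $G$ and a constant $K$ such that, for all $w,w'\in L$ and all $t$, both $d(w(t),w'(t))$ and $|\ell(w)-\ell(w')|$ are at most $Kd(w,w')$.
\end{cit}

In the setting of Citation~\ref{cit:sync} we may also compare words from their ends. By the triangle inequality, if $w=\alpha\sigma$ and $w'=\alpha'\sigma'$ are in $L$ and $\ell(\sigma)=\ell(\sigma')$, then
\begin{equation}\label{eq:backward}
d(\alpha,\alpha')\le 2K\,d(w,w').
\end{equation}

\subsection{Large sets}

\begin{definition}[Thick, large]
A subset of $G$ is \emph{thick} if it contains a left translate $gB$ of every finite set $B\subseteq G$. A subset $A$ is \emph{large} if $AE$ is thick for some finite $E\subseteq G$.
\end{definition}

Large sets are usually called piecewise syndetic. Supersets and right translates of large sets are large, and if $AB$ is large for some finite $B$, then so is $A$. The next lemma is standard (see \cite[Section~4.4]{hindman12}).

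\begin{lemma}\label{lem:large}
If a finite union of sets is large, then one of the sets is large. If a finite union of cosets of a normal subgroup $N$ is large, then $N$ has finite index. In particular, finite subsets of an infinite group are not large.
\end{lemma}

\begin{proof}
Suppose $(A\cup A')E$ is thick and $AE$ is not. Choose a finite set $B_0$ with no left translate inside $AE$. Given a finite set $B$, choose $g$ with $gBB_0\subseteq(A\cup A')E$. For each $b\in B$ the set $gbB_0$ meets $A'E$, so $gB\subseteq A'EB_0^{-1}$. Hence $A'$ is large, and the first claim follows by induction. For the second, $NE$ is thick for some finite $E$. Every finite subset of $G/N$ therefore has at most $|E|$ elements.
\end{proof}

We will also need a form of Poincar\'e recurrence. The pigeonhole argument is the usual one. What matters for us is that a different test set may be chosen for each $e\in E$.

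\begin{lemma}\label{lem:recurrence}
Suppose $AE$ is thick, where $|E|=m$. For each $e\in E$ let $S_e\subseteq G$ have $m+1$ elements, and suppose the sets $e^{-1}S_ee$ together generate an amenable subgroup. Then there are $e\in E$ and distinct $s,s'\in S_e$ with $s^{-1}s'\in A^{-1}A$.
\end{lemma}

\begin{proof}
Let $R$ be the union of the sets $e^{-1}S_ee$. By F\o lner's criterion there is a finite non-empty $B\subseteq\langle R\rangle$ with $|BR^{-1}|<(1+1/m)|B|$. Choose $g$ with $gB\subseteq AE$. For some $e\in E$, the set $B_e=\{b\in B\mid gb\in Ae\}$ has at least $|B|/m$ elements.

The $m+1$ sets $B_et^{-1}$, for $t\in e^{-1}S_ee$, lie in $BR^{-1}$, so two of them meet. Thus there are $b,b'\in B_e$ and distinct $s,s'\in S_e$ with $b^{-1}b'=e^{-1}s^{-1}s'e$. Writing $gb=ae$ and $gb'=a'e$ with $a,a'\in A$, we get $s^{-1}s'=a^{-1}a'$.
\end{proof}

%-------------------------------------------------
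\section{Pumping and recurrence}\label{sec:pumping}

We first derive an obstruction to having any regular combing. We then refine the argument for automatic groups, where it can be iterated.

\subsection{An obstruction to regular combings}

\begin{definition}[Transverse]
Let $v\in G$ have infinite order. An element $k\in G$ is \emph{transverse} to $v$ if $k^{-1}\langle v\rangle k\cap\langle v\rangle=\{1\}$.
\end{definition}

Equivalently, the cosets $v^nk\langle v\rangle$ for $n\in\Z$ are pairwise distinct. The condition is unchanged if $k$ is replaced by $k^{-1}$, or $v$ by a non-trivial power.

\begin{proposition}\label{prop:escape}
Let $G$ be an infinite group with a regular combing. Then there are a large set $A\subseteq G$ and an element $v$ of infinite order such that, for each $k$ transverse to $v$, only finitely many $n\ge0$ satisfy $v^nkv^{-n}\in A^{-1}A$.
\end{proposition}

\begin{proof}
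Fix an automaton for the combing $L$. The sets $A_q$ cover $G$, so one of them is large by Lemma~\ref{lem:large}. Choose $q$ such that $A=A_q$ is large, but $A_{q'}$ is not large for any $q'$ preceding $q$. Fix a word $\omega$ leading from $q$ to an accept state.

We claim that some loop at $q$ has infinite order in $G$. Suppose not, and fix $\alpha\in P_q$. If $x$ is a loop at $q$ of order $p$, then $\alpha x^p\omega$ and $\alpha\omega$ lie in $L$ and represent the same element. So $\alpha x$ lies within $K$ of the fixed path $\alpha\omega$, and hence the loops at $q$ represent only finitely many elements. Any path inside the component of $q$ extends to a loop at $q$ by adding boundedly many edges at each end, so these paths also represent only finitely many elements. Cutting each path to $q$ where it enters this component, we find a finite set $B$ with
\[
A_q\subseteq B\cup\bigcup_{q'\text{ precedes }q}A_{q'}B .
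\]
None of the sets on the right is large, contradicting Lemma~\ref{lem:large}. This proves the claim.

Let $v$ be a loop at $q$ of infinite order, and let $k$ be transverse to $v$. Suppose $v^nkv^{-n}=\alpha^{-1}\alpha'$ with $\alpha,\alpha'\in P_q$. The words
\[
w=\alpha v^n\omega\qquad\text{and}\qquad w'=\alpha'v^n\omega
\]
lie in $L$, and $w^{-1}w'=\omega^{-1}k\omega$ in $G$. They therefore asynchronously $D$-fellow travel, for some $D$ independent of $n$.

In a sequence witnessing this, take the first pair $(i,j)$ with $i\ge\ell(\alpha)$ and $j\ge\ell(\alpha')$. One of these inequalities is an equality. So either $\alpha$ lies within $D'=D+\ell(v)+\ell(\omega)$ of $\alpha'\langle v\rangle$, or $\alpha'$ lies within $D'$ of $\alpha\langle v\rangle$. In other words, one of the cosets $v^nk^{\pm1}\langle v\rangle$ meets the ball of radius $D'$ about $1$. For each sign these cosets are pairwise disjoint as $n$ varies, so this happens for only finitely many $n$.
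\end{proof}

The next definition records what is needed to play Lemma~\ref{lem:recurrence} against Proposition~\ref{prop:escape}.

\begin{definition}[Diffuse]\label{def:diffuse}
An element $v\in G$ of infinite order is \emph{diffuse} if for every finite non-empty $E\subseteq G$ there is a finite set $\Sigma\subseteq G$ of elements transverse to $v$ with the following property. For infinitely many $n>0$ there are sets $S_e\subseteq G$ ($e\in E$), each with $|E|+1$ elements, such that
\begin{enumerate}
\item $s^{-1}s'\in\Sigma$ for all $e\in E$ and all distinct $s,s'\in S_e$, and
\item the sets $e^{-1}v^nS_ev^{-n}e$ together generate an amenable group.
\end{enumerate}
\end{definition}

The sets $S_e$ may depend on $n$, but $\Sigma$ may not. If a positive power of $v$ is diffuse, then so is $v$.

\begin{corollary}\label{cor:criterion}
Let $G$ be an infinite, finitely generated group in which every element of infinite order is diffuse. Then $G$ has no regular combing.
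\end{corollary}

\begin{proof}
Otherwise take $A$ and $v$ from Proposition~\ref{prop:escape}, a finite $E$ with $AE$ thick, and $\Sigma$ from Definition~\ref{def:diffuse}. For infinitely many $n$, Lemma~\ref{lem:recurrence} applied to the sets $v^nS_ev^{-n}$ gives $k\in\Sigma$ with $v^nkv^{-n}\in A^{-1}A$. Since $\Sigma$ is finite, a single $k$ occurs infinitely often, contradicting Proposition~\ref{prop:escape}.
\end{proof}

\subsection{Amenable automatic groups}

For an amenable automatic group, the same tension forces loops to have powers that are central in finite index subgroups. This lets us work backward through the automaton, one component at a time.

\begin{theorem}\label{thrm:amenable}
Every amenable automatic group is virtually abelian.
\end{theorem}

\begin{proof}
Let $G$ be amenable and automatic. Take $L$ and $K$ as in Citation~\ref{cit:sync}, and fix an automaton for $L$. Call a state $q$ \emph{good} if there are a finite index normal subgroup $G_0$ of $G$, with center $Z$, and a set $\Theta$ of words leading from $q$ to accept states, such that
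\begin{enumerate}
\item[(a)] the prefixes of words in $\Theta$ represent only finitely many elements of $G/Z$, and
\item[(b)] $A_q\overline\Theta$ is large.
\end{enumerate}
Note that $Z$ is normal in $G$. By Lemma~\ref{lem:large} some accept state is good, with $G_0=G$ and $\Theta$ consisting of the empty word. Fix a good state $q$ that is not preceded by a good state, along with $G_0$, $Z$, and $\Theta$. By (a) and Lemma~\ref{lem:large}, we can shrink $\Theta$ so that $\overline\Theta\subseteq Zu$ for a single $u\in G$. The set $A=A_q\overline\Theta u^{-1}$ is large.

\medskip
\noindent\emph{Step 1. Let $v$ be a loop at $q$ that lies in $G_0$ and has infinite order modulo $Z$. If $k\in G_0$ and $v^nkv^{-n}\in A^{-1}A$ for infinitely many $n>0$, then $k$ commutes with a positive power of $v$.}

For such an $n$, write $v^nkv^{-n}=(\alpha z)^{-1}(\alpha'z')$, where $\alpha,\alpha'\in P_q$ and $z,z'\in Z$, and where $zu$ and $z'u$ are represented by words $\theta,\theta'\in\Theta$. Put $c=z(z')^{-1}$. Since $Z$ commutes with $v$ and $k$, we have
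\begin{equation}\label{eq:differences}
\alpha^{-1}\alpha'=v^nkv^{-n}c\qquad\text{and}\qquad(\alpha v^n)^{-1}(\alpha'v^n)=kc .
\end{equation}
The words $w=\alpha v^n\theta$ and $w'=\alpha'v^n\theta'$ lie in $L$, and $w^{-1}w'=u^{-1}ku$. Set $D=2K|u^{-1}ku|$.

We first bound $|\ell(\theta)-\ell(\theta')|$. Say $\ell(\theta)\ge\ell(\theta')$; the other case is the same with $k^{-1}$ in place of $k$. Suppose $0\le j\le n$ and $\ell(\theta')+j\ell(v)\le\ell(\theta)$. Deleting the last $\ell(\theta')+j\ell(v)$ letters of $w'$ and of $w$ leaves $\alpha'v^{n-j}$ and $\alpha v^n\theta_j$, for some prefix $\theta_j$ of $\theta$. By \eqref{eq:backward} and \eqref{eq:differences},
\[
|v^j(kc)^{-1}\theta_j|\le D .
\]
By (a), this confines $v^jZ$ to a finite subset of $G/Z$ that does not depend on $n$. Since $v$ has infinite order modulo $Z$, we get $j<J$ for a constant $J$ independent of $n$. So for $n\ge J$ the value $j=J$ is not allowed, which means that $\ell(\theta)-\ell(\theta')<J\ell(v)$.

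Now apply \eqref{eq:backward} to the suffixes of length $\ell(\theta')$, and to those of length $\ell(\theta')+n\ell(v)$. It shows that both elements in \eqref{eq:differences} have norm at most $D+J\ell(v)$. The second bound controls $|c|$, and then the first bounds $|v^nkv^{-n}|$ independently of $n$. Two of these infinitely many conjugates must coincide, which proves Step~1.

\medskip
\noindent\emph{Step 2. For each loop $v$ at $q$, there is a finite index normal subgroup $G_1$ of $G$, contained in $G_0$, whose center contains a positive power of $v$.}

Passing to a power, assume $v\in G_0$. If $v$ has finite order modulo $Z$, take $G_1=G_0$. Otherwise let $C$ be the subgroup of elements of $G_0$ that commute with some positive power of $v$. Choose a finite $E$ with $AE$ thick.

Suppose $[G_0:C]>|E|$, and choose $S\subseteq G_0$ consisting of $|E|+1$ elements from distinct left cosets of $C$. Since $G$ is amenable, for every $n$ we can apply Lemma~\ref{lem:recurrence} with each $S_e$ equal to $v^nSv^{-n}$. Hence there are distinct $s,s'\in S$ such that $k=s^{-1}s'$ satisfies $v^nkv^{-n}\in A^{-1}A$ for infinitely many $n$. Step~1 gives $k\in C$, a contradiction.

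So $C$ has finite index in $G$. It is therefore finitely generated, and centralizes a single positive power of $v$. Its normal core in $G$ is the required $G_1$.

\medskip
\noindent\emph{Step 3. Conclusion.}

Let $x$ and $y$ be non-empty loops at $q$. By Step~2, $x^ay^b=y^bx^a$ in $G$ for some $a,b>0$. Both sides are loops at $q$, and $L$ maps injectively to $G$, so this is an equality of words. Hence $x$ and $y$ are powers of a common word.

If there is a non-empty loop $v$ at $q$, it follows that every path inside the component of $q$ is labeled by a subword of a power of $v$; in this case take $G_1$ from Step~2. If there is none, take $G_1=G_0$. In either case, writing $Z_1$ for the center of $G_1$, the paths inside the component represent only finitely many elements of $G/Z_1$. Moreover, $Z_1$ contains the finite index subgroup $Z\cap G_1$ of $Z$, so (a) holds with $Z_1$ in place of $Z$.

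Suppose the start state is not in the component of $q$. Then $P_q$ is a finite union of sets $P_{q'}sR$, one for each edge entering the component. Here $q'$ is the initial state of the edge, $s$ is its label, and $R$ is the set of labels of paths from its terminal state to $q$. By (b) and Lemma~\ref{lem:large}, one of the sets $A_{q'}\overline{sR\Theta}$ is large. Since $sR\Theta$ satisfies (a) for $Z_1$, the state $q'$ is good. But $q'$ precedes $q$, contradicting our choice.

So the start state is in the component of $q$. The large set $A_q\overline\Theta$ then lies in finitely many cosets of $Z_1$, and by Lemma~\ref{lem:large} the abelian group $Z_1$ has finite index in $G$.
\end{proof}

%-------------------------------------------------
\section{Thompson's groups and their relatives}\label{sec:examples}

It remains to check that, in the groups of interest, all elements of infinite order are diffuse. Homeomorphisms act on the left, so if $f$ is supported in $I$, then $gfg^{-1}$ is supported in $g(I)$. A non-empty set $J$ is \emph{wandering} for $v$ if the sets $v^n(J)$, $n\in\Z$, are pairwise disjoint.

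\begin{lemma}\label{lem:wandering}
A non-trivial homeomorphism $k$ supported in a wandering set $J$ for $v$ is transverse to $v$.
\end{lemma}

\begin{proof}
Suppose $k^{-1}v^ak=v^b$ with $a\ne0$. For $c\notin\{0,-a\}$ the left side carries $v^c(J)$ to $v^{a+c}(J)$, so $a=b$. Then $v^a$ commutes with $k$ and so preserves its support. This is impossible, since $v^a(J)\cap J=\emptyset$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Given $m$ families, each consisting of $m$ pairwise disjoint non-empty open subintervals of $(0,1)$, one can choose an interval from each family so that the chosen intervals are pairwise disjoint.
\end{lemma}

\begin{proof}
Among all the intervals take one whose right endpoint $b$ is least, and choose it for its family. Each other family has at most one interval with left endpoint less than $b$, by minimality of $b$. Discard the leftmost interval of each other family, and apply induction.
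\end{proof}

\subsection{The line and the circle}

\begin{proposition}\label{prop:line}
In a locally moving group $G$ of homeomorphisms of the line or circle, every element of infinite order is diffuse.
\end{proposition}

\begin{proof}
Let $v\in G$ have infinite order. Passing to a power, we can assume that $v$ preserves orientation, and that it has a fixed point if it has a periodic point. Then either $v$ has a wandering open interval $J$, or, by Poincar\'e's classification, $v$ is conjugate to an irrational rotation of the circle.

In the second case, let $J$ be any non-empty open interval that is not dense. In both cases, every non-trivial $k$ supported in $J$ is transverse to $v$. In the first case this is Lemma~\ref{lem:wandering}. In the second, $k^{-1}v^ak=v^b$ with $a\ne0$ forces $a=b$, by comparing rotation numbers. The fixed set of $k$ is then non-empty, closed, and invariant under the minimal homeomorphism $v^a$, so $k=1$.

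Let $E\subseteq G$ have $m\ge1$ elements. Choose disjoint open intervals $I_0,\dots,I_m$ in $J$, and non-trivial $f_i\in G$ supported in $I_i$. Each $f_i$ fixes an interval pointwise, so has infinite order. Let
\[
\Sigma=\{f_i^j\mid 0\le i\le m,\ 0<|j|\le m\}.
\]
Fix $n>0$. For each $e\in E$, the $m+1$ intervals $e^{-1}v^n(I_i)$ are pairwise disjoint, and on the circle at least $m$ of them avoid a fixed base point. By Lemma~\ref{lem:greedy} there are indices $i(e)$ such that the intervals $e^{-1}v^n(I_{i(e)})$, for $e\in E$, are pairwise disjoint. Put $S_e=\{f_{i(e)}^j\mid0\le j\le m\}$. Condition (1) of Definition~\ref{def:diffuse} holds by construction. The elements $e^{-1}v^nf_{i(e)}v^{-n}e$ have disjoint supports, so they generate an abelian group, and (2) holds as well.
\end{proof}

\subsection{R\"over--Nekrashevych groups}

Let $d\ge2$, let $\tree_d$ be the rooted $d$-ary tree, and let $C_d=\{1,\dots,d\}^\N$ be its boundary. The \emph{cone} on a finite word $w$ is the set of sequences beginning with $w$, and its \emph{depth} is the length of $w$. A homeomorphism of $C_d$ is a \emph{similarity} on this cone if it acts there by $w\kappa\mapsto w'g(\kappa)$, for some word $w'$ and some $g\in\Aut(\tree_d)$. We call $g$ its \emph{section} at the cone.

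For a self-similar group $H\le\Aut(\tree_d)$, the \emph{R\"over--Nekrashevych group} $V_d(H)$ consists of the homeomorphisms that are similarities, with sections in $H$, on all sufficiently deep cones \cite{roever99,nekrashevych04}. The smallest of these groups is the Higman--Thompson group $V_d=V_d(\{1\})$, with $V_2=V$. The largest is the group $\mathcal A_d=V_d(\Aut(\tree_d))$ of almost automorphisms.

The next lemma is a version of the dichotomy between elliptic elements and translations in $\mathcal A_d$ \cite{leboudec19}; for $V$ see also \cite{brin04}. We prove it in the form we need.

\begin{lemma}\label{lem:dichotomy}
Every element of $\mathcal A_d$ has a positive power $v$ such that either $v\in\Aut(\tree_d)$, or $v$ has a wandering cone on which $v^n$ is a similarity for all $n\ge0$.
\end{lemma}

\begin{proof}
Let $v\in\mathcal A_d$ be a similarity on all cones of depth $D$. Call a cone \emph{stable} if every $v^n$ with $n\ge0$ is a similarity on it. For $x\in C_d$, let $\lambda_n(x)\in\Z$ be the amount by which $v^n$ increases the depth of small cones about $x$. If $\lambda_n(x)\ge-c$ for all $n\ge0$, then the cone of depth $D+c$ about $x$ is stable, since by induction its images are cones of depth at least $D$.

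Suppose first that $(\lambda_n(x))_{n\ge0}$ is bounded below for every $x$. By compactness, all cones of some depth $t$ are stable. There are only finitely many ordered partitions of $C_d$ into $d^t$ cones, so for some $n<n'$ the maps $v^n$ and $v^{n'}$ send each cone of depth $t$ to the same image. Then $v^{n'-n}$ maps each of these cones to itself by a similarity, so it lies in $\Aut(\tree_d)$.

Otherwise, for some $x$ the sequence $\lambda_n(x)$ reaches a new strict minimum infinitely often. Choose two such times $n<n'$ for which $v^n(x)$ and $v^{n'}(x)$ lie in the same cone $B$ of depth $D$. Let $B'\subsetneq B$ be the cone about $v^n(x)$ of depth $D+\lambda_n(x)-\lambda_{n'}(x)$. By induction on $j\le n'-n$, the set $v^j(B')$ is a cone of depth $D+\lambda_{n+j}(x)-\lambda_{n'}(x)\ge D$. In particular $v^{n'-n}(B')=B$.

Replace $v$ by $v^{n'-n}$, and redefine $D$ and $\lambda_n$ accordingly. The non-empty open set $Y=B\setminus v^{-1}(B)$ is wandering. For the uniform probability measure $\mu$ on $C_d$, we get
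\[
\int_Y\sum_{n\ge0}d^{-\lambda_n(y)}\,\mathrm{d}\mu(y)=\sum_{n\ge0}\mu(v^n(Y))\le1 .
\]
So $(\lambda_n(y))_{n\ge0}$ is bounded below for some $y\in Y$, and a small cone about $y$ is both stable and wandering.
\end{proof}

\begin{proposition}\label{prop:cantor}
If $[V_d,V_d]\le G\le\mathcal A_d$, then every element of $G$ of infinite order is diffuse.
\end{proposition}

\begin{proof}
Let $v\in G$ have infinite order. We may assume it satisfies one of the alternatives of Lemma~\ref{lem:dichotomy}. Let $E\subseteq G$ have $m\ge1$ elements.

Suppose first that $v$ has a wandering cone $J$ on which every $v^n$ with $n\ge0$ is a similarity. Choose $D$ such that each $e^{-1}$, for $e\in E$, is a similarity on all cones of depth $D$. Choose disjoint cones $I_1,\dots,I_m\subseteq J$ whose depths exceed that of $J$ by at least $D$. Then every set $e^{-1}v^n(I_i)$ is a cone. The copy of $[V_d,V_d]$ supported on $I_i$ contains an element $f_i\in G$ of infinite order, and all its non-trivial powers are transverse to $v$ by Lemma~\ref{lem:wandering}. Two cones are disjoint exactly when the corresponding open $d$-adic subintervals of $(0,1)$ are, so Lemma~\ref{lem:greedy} applies to cones. We can now choose $\Sigma$ and the $S_e$ exactly as in the proof of Proposition~\ref{prop:line}.

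Now suppose $v\in\Aut(\tree_d)$. Here we will use finite groups instead of abelian ones. Note that any finite collection of cones is preserved, cone by cone, by some positive power of $v$. Since $v$ has infinite order and $C_d$ is compact, there is a point $\xi$ such that no non-trivial power of $v$ is the identity on a neighborhood of $\xi$. Choose a cone $U$ about $\xi$ so small that $Y=\bigcup_{e\in E}e^{-1}(U)$ is not all of $C_d$.

Say that a cone $W$ \emph{matches} $U$ if some positive power of $v$ preserves both $U$ and $W$ and has the same section at both. Every cone $W$ contains a cone that does not match $U$. Indeed, suppose $W$ and its $d$ maximal proper subcones all match $U$. Then a single power $v^a$ preserves all these cones, and has the same section $g$ at each of them as at $U$. So $g$ fixes the first level of $\tree_d$ and equals each of its own sections there. By induction on the level $g=1$, and $v^a$ is the identity on $U$, contrary to the choice of $\xi$.

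We can therefore choose cones $W_{e,i}$, for $e\in E$ and $0\le i\le m$, none of which matches $U$, such that the sets $e^{-1}(W_{e,i})$ are disjoint from each other and from $Y$. For fixed $e$, the cones $U,W_{e,0},\dots,W_{e,m}$ are then pairwise disjoint. Let $\tau_{e,i}\in V_d$ be the involution that exchanges $U$ and $W_{e,i}$ with trivial sections and fixes all other points. For $i\ne j$ the element $\tau_{e,i}\tau_{e,j}$ has order $3$. It equals the commutator $(\tau_{e,j}\tau_{e,i})^2$, so it lies in $G$. Put
\[
S_e=\{\tau_{e,0}\tau_{e,i}\mid0\le i\le m\}\qquad\text{and}\qquad\Sigma=\{\tau_{e,i}\tau_{e,j}\mid e\in E,\ i\ne j\}.
\]
Condition (1) of Definition~\ref{def:diffuse} holds.

To see that $k=\tau_{e,i}\tau_{e,j}\in\Sigma$ is transverse to $v$, suppose $k^{-1}v^ak=v^b$ with $a>0$. Since $k^3=1$ we get $v^{a^3}=v^{b^3}$, so $a=b$. Replacing $a$ by a multiple, we can assume that $v^a$ preserves $U$ and $W_{e,j}$. As $k$ commutes with $v^a$ and carries $U$ to $W_{e,j}$ with trivial section, $W_{e,j}$ matches $U$, a contradiction.

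Finally, let $n$ be any of the infinitely many positive integers for which $v^n$ preserves $U$ and every $W_{e,i}$. The involution $t_{e,i}=e^{-1}v^n\tau_{e,i}v^{-n}e$ exchanges $e^{-1}(U)\subseteq Y$ with $e^{-1}(W_{e,i})$ and fixes everything else. Moreover, $e^{-1}(W_{e,i})$ is fixed pointwise by all the other $t_{e',i'}$. So each non-trivial orbit of the group $\Gamma$ generated by the $t_{e,i}$ consists of one point $y\in Y$ together with the points $t_{e,i}(y)$, and has size at most $1+m(m+1)$. A finitely generated group has only finitely many subgroups of each finite index, so $\Gamma$ has only finitely many point stabilizers. They have finite index and trivial intersection, so $\Gamma$ is finite. Since $\Gamma$ contains every $e^{-1}v^nS_ev^{-n}e$, condition (2) holds.
\end{proof}

Combining the two propositions with Corollary~\ref{cor:criterion} gives the main theorem.

\begin{theorem}\label{thrm:main}
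Thompson's groups $F$, $T$, and $V$ are not automatic, or even asynchronously automatic. The same holds for every finitely generated group that is a locally moving group of homeomorphisms of the line or circle, a R\"over--Nekrashevych group, or the commutator subgroup of a R\"over--Nekrashevych group.
\end{theorem}

\begin{proof}
The standard actions of $F$ on $(0,1)$ and of $T$ on the circle are locally moving, and $V=V_2(\{1\})$, so it is enough to prove the second statement. Each $V_d(H)$, and its commutator subgroup, lies between $[V_d,V_d]$ and $\mathcal A_d$. All the groups in question are infinite, and by Propositions~\ref{prop:line} and~\ref{prop:cantor} their elements of infinite order are diffuse. By Corollary~\ref{cor:criterion} they have no regular combing over any finite generating set. By Citation~\ref{cit:async} they are neither automatic nor asynchronously automatic.
\end{proof}

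\end{document}
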